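\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\win}{\mathrm{win}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\rlb}{\textsf{RLB}}

\title{Fair Leader Election with Full Information:\\
$O(\log^* n)$ Rounds and the Optimal Cheaters' Edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study leader election in the full-information model, where $n$ players communicate by broadcast and some of them collude with unlimited computational power. A coalition holding a $\beta$ fraction of the players is entitled to win with probability $\beta$. A protocol has \emph{bounded cheaters' edge} if every coalition, of every size, wins with probability $O(\beta)$. The best previous protocol with this property takes polylogarithmically many rounds (Antonakopoulos, STOC 2006), although $\log^* n+O(1)$ rounds suffice to elect an honest leader with constant probability. We give an explicit protocol with bounded cheaters' edge in $2\log^* n+O(1)$ rounds, and one in which every coalition wins with probability at most $\beta+\beta^{2-o(1)}$ in $3\log^* n+O(1)$ rounds. We also determine how fair an election can be. For coalitions of between $2$ and $n/2$ players, the optimal winning probability is
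\[
\beta+\Theta\big(\beta^2\log(1/\beta)\big).
\]
The lower bound holds for any number of rounds. The upper bound is attained in $O(\log^* n)$ rounds for any prescribed coalition size, and in $O(\log\log n)$ rounds for all sizes at once. All our protocols tolerate a $\frac12-\delta$ fraction of cheaters, for any fixed $\delta>0$.
\end{abstract}

\section{Introduction}

Consider $n$ parties who have to pick one of themselves for a valuable role, such as proposing the next entry of a ledger or tossing a coin on behalf of the group. A procedure for doing so has to deal with several difficulties:
\begin{itemize}
\item \emph{No trusted randomness:} All coins are tossed by the parties, and a party can lie about her coins.
\item \emph{No secrets:} Messages are public and cheaters are computationally unbounded, so cryptography is of no use.
\item \emph{Unknown coalitions:} There may be one cheater, or almost half of the parties may be working together.
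\item \emph{Unfair advantage:} A group of ten among a million parties should not win one election in a hundred.
\item \emph{Latency:} Each round requires everybody to synchronize, so there should be very few rounds.
\end{itemize}

This is leader election in the full-information model of Ben-Or and Linial~\cite{BL85}. Most of the literature measures a protocol by its \emph{resilience}, the largest coalition against which an honest leader is elected with constant probability. Half of the players can always force a win~\cite{Sak89}. Any smaller constant fraction can be tolerated in $\log^* n+O(1)$ rounds~\cite{RZ01,Fei99}.

Resilience does not rule out unfair advantage, since it allows a single cheater to win with constant probability. The natural benchmark for a coalition of $t$ players is its \emph{fair share} $\beta=t/n$. Guarantees proportional to $\beta$ go back to Ben-Or and Linial~\cite{BL85} and to Alon and Naor~\cite{AN93}. Antonakopoulos~\cite{Ant06} named the relative gain over the fair share the \emph{cheaters' edge}. Solving a problem of Alon and Naor, he gave the first explicit protocol whose edge is bounded for every $t$. It takes polylogarithmically many rounds, and his five-round protocol covers only $t=O(n/\log n)$. To our knowledge, two questions have remained open. Can the edge be bounded for every $t$ in $O(\log^* n)$ rounds? And how small can the edge be, in any number of rounds?

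\subsection{Our protocols and results}

We answer both questions. Throughout, $\delta\in(0,1/4]$ is a fixed constant, on which the constants in our upper bounds may depend. Our protocols run in polynomial time, and they elect an honest leader with probability $\Omega(1)$ whenever $\beta\le\frac12-\delta$.

\paragraph{Bounded edge in $O(\log^* n)$ rounds.}
Our basic protocol is \emph{Random Light Bin} (\rlb), a variant of Feige's lightest-bin protocol~\cite{Fei99}. Every player joins a bin. The members of the lightest bin then draw, among the bins that are not overloaded, the one that continues. In $2\log^* n+O(1)$ rounds, \rlb{} holds every coalition to winning probability $O(\beta)$ (Theorem~\ref{thm:rlb}).

\paragraph{Vanishing edge.}
We use leaders elected by \rlb{} to run a second election, with a parameter that trades rounds for fairness (Theorem~\ref{thm:refine}). It gives the following bounds on the winning probability.
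\begin{itemize}
\item \textbf{All sizes, fast} (Corollary~\ref{cor:fast}): $\beta+O\big(\beta^2\,2^{\sqrt{2\log(1/\beta)}}\big)$, in $3\log^* n+O(1)$ rounds. This is $\beta+\beta^{2-o(1)}$ as $\beta\to0$.
\item \textbf{All sizes, optimal} (Corollary~\ref{cor:opt}): $\beta+O(\beta^2\log(2/\beta))$, in $O(\log\log n)$ rounds.
\item \textbf{One size, fast and optimal} (Corollary~\ref{cor:one}): the second bound for any one prescribed size, and the first for all the others, in $3\log^* n+O(1)$ rounds.
\end{itemize}

\paragraph{Coin flipping.}
If the leader tosses a coin, we obtain collective coin flipping with bias $O(t/n)$ for every $t$ simultaneously, in $O(\log^* n)$ rounds (Corollary~\ref{cor:coin}).

\paragraph{Impossibility results.}
For large $n$, every protocol, and every $2\le t\le n/2$, some coalition of size $t$ wins with probability $\beta+\Omega(\beta^2\log(1/\beta))$ (Theorem~\ref{thm:lower}). Hence the optimal cheaters' edge is $\Theta(\beta\log(1/\beta))$.

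\subsection{Challenges and Technical Novelty}

Fast protocols repeatedly replace a committee of $m$ players by one of $\mathrm{polylog}(m)$ players. The fraction of cheaters grows by an \emph{additive} $1/\mathrm{polylog}(m)$, which can be far more than $\beta$. We need a \emph{multiplicative} bound, without knowing $\beta$. In \rlb{} the two ranges of $\beta$ are handled by different parts of the same rule. A large coalition may control the draw, but every bin it can select has nearly the original fraction of cheaters. A small coalition may concentrate in a few bins, but it has almost no effect on the draw. Overloading bins in order to disqualify them does not help, because an overloaded bin uses up more than the average number of cheaters.

For the lower bound, it is known that a $\beta$ fraction of the players can raise the probability of a fixed event from $\mu$ to $\mu^{1-\beta}$~\cite{GGL98}. This suggests letting one half of a coalition work for the other half. The gain from doing so is of order $\beta^2\log(1/\beta)$, but the working half may lose its own chance of election, which is of order $\beta$. We choose the beneficiaries at random and stop the attack when the \emph{average} likelihood ratio of the transcript reaches $2$. The averaged attack can then be reflected about honest play. If it costs the working half a lot, its reflection is itself a profitable attack.

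\subsection{Related Literature}

The work closest to ours is that of Antonakopoulos~\cite{Ant06}, discussed above. Alon and Naor~\cite{AN93} gave the first protocols that withstand linear coalitions, and Boppana and Narayanan~\cite{BN00} reached every constant fraction below one half. Zuckerman~\cite{Zuc97} used samplers to select committees, and Russell and Zuckerman~\cite{RZ01} and Feige~\cite{Fei99} reduced the number of rounds to $\log^* n+O(1)$. Chattopadhyay, Gurumukhani, Ringach and Servedio~\cite{CGRS25} show that $\log^* n-O(1)$ rounds are necessary against linear coalitions when messages are short. Our messages are longer than those covered by their bound.

We take several tools from this literature. The bins are Feige's, and the draw uses the recursive majority function of~\cite{BL85}. Our second election shrinks a list of candidates with extractors, as in~\cite{Zuc97,RZ01,GVZ06}, and applies random shifts, a device used for random selection by Sanghvi and Vadhan~\cite{SV08}. Reweighting messages by their conditional value is a standard attack. Haitner and Karidi-Heller~\cite{HK20}, for example, analyze such an attack using relative entropy.

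Further afield, Chung, Chan, Wen and Shi~\cite{CCWS21} and Komargodski, Matsuo, Shi and Wu~\cite{KMSW22} obtain approximately fair elections in $O(\log\log n)$ and $O(\log^* n)$ rounds, even against a dishonest majority. Their protocols rely on cryptography and do not apply in our model.

\section{Leader Election with Full Information}

This section defines the model, the benchmark and our basic protocol. We write $\log$ for the base-$2$ logarithm.

\subsection{Player Model}

There are $n\ge2$ players and finitely many rounds. In each round, every player broadcasts a message from a finite set. A \emph{good} player draws her message with fresh randomness, from a distribution determined by the transcript of the earlier rounds. The final transcript determines a leader.

A coalition $B$ of \emph{bad} players is fixed before the protocol starts. In each round it sees the good players' messages and then chooses its own arbitrarily. Missing or invalid messages are replaced by a default.

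\subsection{The Fair Share Benchmark}

\begin{definition}[Cheaters' edge]
Let $\win(B)$ be the maximum, over the strategies of $B$, of the probability that the leader is in $B$. For $t\ge1$, let $\win_t=\max_{|B|=t}\win(B)$ and $\beta=t/n$. The \emph{cheaters' edge} at size $t$ is $\win_t/\beta-1$.
\end{definition}

A uniformly random coalition that plays honestly wins with probability $\beta$, so the edge is nonnegative. We call a family of protocols \emph{resilient} if there is a $c>0$, depending only on $\delta$, such that $\win_t\le1-c$ whenever $\beta\le\frac12-\delta$.

\subsection{The Random Light Bin Protocol}

The \emph{recursive majority} of $3^D$ bits is the value of the complete ternary tree of depth $D$ whose internal nodes are majority gates.

\rlb{} maintains a committee, initially all the players. Let $m_0=m_0(\delta)$ be a sufficiently large constant. While the committee has size $m>m_0$, set
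\[
\lambda=\lceil\log m\rceil,\qquad k=\lfloor m/\lambda^{28}\rfloor,\qquad s=m/k,\qquad \Delta=3\sqrt{s\lambda},
\]
and run the following two-round \emph{stage}.
\begin{enumerate}
\item Every member announces a uniformly random bin in $\{1,\dots,k\}$. If some bin has fewer than $s/4$ members, the stage aborts and the first $\lceil s\rceil$ members form the next committee. Otherwise, call a bin \emph{light} if it has at most $s+\Delta$ members, and number the light bins $0,\dots,k'-1$. There is at least one, since the average size is $s$.
\item Let $D$ be the largest integer with $3^D\le s/4$. The first $3^D$ members of the lightest bin (ties broken by index) form the \emph{jury}. Each juror announces $2\lambda$ random bits. Let $z$ be the $2\lambda$-bit integer whose $i$th bit is the recursive majority of the jurors' $i$th bits. Light bin number $z\bmod k'$ is the next committee.
\end{enumerate}
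Once the committee has at most $m_0$ members, we finish with a standard elimination in pairs. While at least three members remain, the first one names a uniformly random other member, and both leave. The first remaining member is the leader.

For large $m_0$, every stage satisfies
\begin{equation}\label{eq:params}
\lambda^{28}\le s\le2\lambda^{28},\qquad \Delta/s\le\lambda^{-13}\le1/4,
\end{equation}
and the next committee has at most $2s\le4\lambda^{28}$ members. We have not optimized the exponents.

\section{Performance Guarantees for \rlb}\label{sec:rlb}

In this section we show that \rlb{} has bounded edge at every coalition size.

\begin{theorem}\label{thm:rlb}
\rlb{} takes at most $2\log^* n+O(1)$ rounds. There are constants $C_0,c_0>0$, depending only on $\delta$, such that $\win_t\le C_0\beta$ for every $t$, and $\win_t\le1-c_0$ whenever $\beta\le\frac12-\delta$.
\end{theorem}

Suppose that the leader announces a random bit. Each value then has probability at most $\frac12(1-\win_t)+\win_t$, which gives the following.

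\begin{corollary}[Coin Flipping]\label{cor:coin}
There is an explicit coin-flipping protocol with $2\log^* n+O(1)$ rounds in which, for every $t$, no coalition of size $t$ can give either outcome probability more than $\frac12+O(t/n)$.
\end{corollary}

\subsection{The Effect of One Stage}

We need the following property of recursive majority, due to Ben-Or and Linial~\cite{BL85}. Appendix~\ref{app:rlb} includes a proof.

\begin{lemma}\label{lem:maj}
Suppose that $b$ of the $3^D$ inputs of recursive majority are bad and the others are independent uniform bits. For each $\sigma\in\{0,1\}$, the probability that some choice of the bad inputs gives output $\sigma$ is at most $(1+b2^{-D})/2$.
\end{lemma}

The next lemma gives both an additive and a multiplicative bound for a stage. The first yields resilience and the second yields bounded edge.

\begin{lemma}\label{lem:stage}
Suppose that a stage starts with $m$ members, of whom a fraction $x\le1/2$ is bad. Let $x'$ be the bad fraction of the next committee. For an absolute constant $C$ and every strategy of the coalition,
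\[
\Pr\big[x'>x+2\lambda^{-13}\big]\le m^{-2}
\qquad\text{and}\qquad
\E[x']\le(1+C/\lambda)\,x.
\]
\end{lemma}

\begin{proof}
If $x=0$ then $x'=0$, so assume that $x\ge1/m$. Let $\mathcal E$ be the event that the number of good members in every bin is within $\Delta$ of its mean $(1-x)s$. By Bernstein's inequality,
\[
\Pr[\neg\mathcal E]\le2k\,e^{-\Delta^2/(3s)}=2k\,e^{-3\lambda}\le m^{-2}.
\]
Thus $\neg\mathcal E$ contributes at most $x/m$ to $\E[x']$. Fix any outcome of the first round, including the bad messages, for which $\mathcal E$ holds. Every bin has at least $s/2-\Delta\ge s/4$ members, so the stage does not abort.

The bad fraction of each light bin is at most
\begin{equation}\label{eq:additive}
1-\frac{(1-x)s-\Delta}{s+\Delta}=\frac{xs+2\Delta}{s+\Delta}\le x+\frac{2\Delta}{s}.
\end{equation}
By \eqref{eq:params}, this proves the first claim. If $x\ge\lambda\Delta/s$, the right side is at most $(1+2/\lambda)x$, and the second claim follows too.

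Now let $x<\lambda\Delta/s\le\lambda^{-12}$. A bin that is not light has more than $s+\Delta-((1-x)s+\Delta)=xs$ bad members. The average over all bins is exactly $xs$, so the average over the light bins is at most $xs$. The average bad fraction of the light bins is therefore at most
\begin{equation}\label{eq:average}
\frac{xs}{(1-x)s-\Delta}=\big(1+O(\lambda^{-12})\big)x.
\end{equation}

It remains to show that the draw is nearly uniform. The lightest bin has at most $s$ members, so the number of bad jurors satisfies
\[
b\le xs+\Delta\le(\lambda+1)\Delta\le6\lambda^{3/2}\sqrt s.
\]
Since $3^D>s/12$ and $\log_32>5/8$,
\[
b2^{-D}\le6\lambda^{3/2}\sqrt s\,(12/s)^{5/8}\le30\lambda^{3/2}s^{-1/8}\le30\lambda^{-2}.
\]
The good jurors' bits are independent across the $2\lambda$ positions. By Lemma~\ref{lem:maj}, each value of $z$ has probability at most $2^{-2\lambda}(1+30\lambda^{-2})^{2\lambda}\le2^{-2\lambda}e^{60/\lambda}$. As $k'\le2^\lambda$, each light bin corresponds to at most $2^{2\lambda}/k'+1\le(1+2^{-\lambda})2^{2\lambda}/k'$ values of $z$. It is therefore selected with probability at most $(1+O(1/\lambda))/k'$. Together with \eqref{eq:average}, this proves the second claim.
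\end{proof}

\subsection{Fairness of \rlb{} (Proof of Theorem~\ref{thm:rlb})}

\begin{proof}
Let $m_j$, $\lambda_j$ and $x_j$, for $j\ge1$, be the values of $m$, $\lambda$ and $x$ for the $j$th committee. For $y$ above a constant, $m_j\le y^{30}$ implies $m_{j+1}\le4(30\log y+1)^{28}\le(\log y)^{30}$. So there are at most $\log^* n+O(1)$ stages. The elimination takes at most $m_0$ more rounds.

For large $m_0$ we have $\lambda_{j+1}\le\lambda_j/2$. On every execution, the sum of $1/\lambda_j$ over the stages is then at most $2/\log m_0$. We can therefore choose $m_0$ so that, on every execution,
\begin{equation}\label{eq:sums}
\prod_j(1+C/\lambda_j)\le2,\qquad \sum_j2\lambda_j^{-13}<\delta,\qquad \sum_jm_j^{-2}\le\frac12.
\end{equation}

Let $J$ be the first index at which $x_J>1/2$ or $m_J\le m_0$. By Lemma~\ref{lem:stage}, the process $x_j\prod_{i<j}(1+C/\lambda_i)^{-1}$, stopped at $J$, is a supermartingale. Hence $\E[x_J]\le2\beta$. If the leader is bad, then $x_J\ge1/m_0$. Markov's inequality gives $\win_t\le2m_0\beta$.

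Now let $\beta\le\frac12-\delta$. By Lemma~\ref{lem:stage} and \eqref{eq:sums}, the elimination starts with a strict good majority with probability at least $1/2$. A step preserves this majority if it removes a bad member or if no bad member is left. Whoever the speaker is, this happens with probability at least $1/m_0$. A strict good majority among one or two members includes all of them. So the leader is good with probability at least $c_0=m_0^{-m_0}/2$.
\end{proof}

\section{Elections with Vanishing Edge}\label{sec:refine}

In this section we replace the constant $C_0$ of Theorem~\ref{thm:rlb} by a factor that tends to $1$ as $\beta\to0$. We run many copies of \rlb{} in parallel and call their leaders \emph{helpers}. The helpers supply the randomness for a second election, in which all $n$ players are candidates.

\subsection{The Two-Phase Protocol}

A \emph{$(\kappa,\varepsilon)$-extractor} is a function $\Ext:\{0,1\}^r\times\{0,1\}^d\to\{0,1\}^\ell$ such that $\Ext(X,Y)$ is within total variation distance $\varepsilon$ of uniform whenever $X$ has min-entropy at least $\kappa$ and $Y$ is uniform and independent of $X$.

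\begin{theorem}[Guruswami, Umans and Vadhan~\cite{GUV09}]\label{thm:guv}
For all positive integers $r\ge2\ell$ and all $\varepsilon\in(0,1)$, there is an explicit $(2\ell,\varepsilon)$-extractor $\Ext:\{0,1\}^r\times\{0,1\}^d\to\{0,1\}^\ell$ with $d=O(\log r+\log(1/\varepsilon))$.
\end{theorem}

For such an extractor and every $S\subseteq\{0,1\}^\ell$,
\begin{equation}\label{eq:sampler}
\Big|\big\{x:\ \Pr_y[\Ext(x,y)\in S]>|S|2^{-\ell}+\varepsilon\big\}\Big|<2^{2\ell},
\end{equation}
since otherwise the uniform distribution on these $x$ would violate the definition.

We fix three constants. Let $R\ge2$ be an integer with $(1-c_0/2)^R\le1/16$. Let $A\ge1$ be such that Theorem~\ref{thm:guv}, with $r=R\ell$ and $\varepsilon=2^{-\eta}/\ell$, gives $d\le A(\log\ell+\eta)$ for all $\ell\ge2$ and $\eta\ge0$. Let $\ell_*\ge\max\{16,4/c_0\}$ be such that $\log^2\ell\le\ell/(4A)$ for all $\ell>\ell_*$.

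\begin{definition}[Accuracy schedule]
An \emph{accuracy schedule} is a function $\eta$ on the integers $\ell>\ell_*$ with $\log^2\ell\le\eta(\ell)\le\ell/(4A)$. Its \emph{critical length} at $\beta$ is
\[
\Lambda(\beta)=\max\big(\{1\}\cup\{\ell>\ell_*:\ \eta(\ell)<2\log(1/\beta)\}\big).
\]
\end{definition}

Let $\ell_0=2\lceil\log n\rceil$. As long as $\ell_j>\ell_*$, let $\varepsilon_j=2^{-\eta(\ell_j)}/\ell_j$, let $\Ext_j$ be the extractor with parameters $r=R\ell_j$, $\ell=\ell_j$ and $\varepsilon=\varepsilon_j$, and let $\ell_{j+1}$ be its seed length $d$. Then
\begin{equation}\label{eq:lengths}
\ell_{j+1}\le2A\,\eta(\ell_j)\le\ell_j/2.
\end{equation}
Let $K$ be the first index with $\ell_K\le\ell_*$. The protocol maintains a list of candidates $f_j:\{0,1\}^{\ell_j}\to\{1,\dots,n\}$, starting from $f_0(w)=1+(w\bmod n)$.
\begin{enumerate}
\item Run $1+(R+1)\sum_{j<K}\ell_j=O(\log n)$ copies of \rlb{} in parallel, with independent randomness. Each copy elects a helper, who is assigned in advance to one of the tasks below. A player elected several times uses fresh randomness for each task.
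\item For $j=0,\dots,K-1$, run the following one-round \emph{step}. Each of $(R+1)\ell_j$ helpers announces a random bit. The bits form strings $x\in\{0,1\}^{R\ell_j}$ and $z\in\{0,1\}^{\ell_j}$. Set $f_{j+1}(y)=f_j(\Ext_j(x,y)\oplus z)$.
\item The last helper announces a random $w\in\{0,1\}^{\ell_K}$. The leader is $f_K(w)$.
\end{enumerate}

\subsection{Guarantees for the Two-Phase Protocol}

\begin{theorem}\label{thm:refine}
For every accuracy schedule, the two-phase protocol is resilient, takes at most $2\log^* n+K+O(1)$ rounds, and satisfies, for every $t$,
\[
\win_t\le\beta\exp\big(O(\beta\Lambda(\beta))\big).
\]
The constants depend only on $\delta$.
\end{theorem}

When $\beta\Lambda(\beta)=O(1)$, the bound is $\beta+O(\beta^2\Lambda(\beta))$. A larger schedule lowers the critical length but shrinks the list more slowly. The next three corollaries are three choices of schedule, and Appendix~\ref{app:refine} has the calculations.

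\begin{corollary}[Fast Elections]\label{cor:fast}
There is an explicit resilient protocol with $3\log^* n+O(1)$ rounds such that $\win_t\le\beta+O\big(\beta^2\,2^{\sqrt{2\log(1/\beta)}}\big)$ for every $t$.
\end{corollary}

\begin{corollary}[Optimal Edge at Every Size]\label{cor:opt}
There is an explicit resilient protocol with $O(\log\log n)$ rounds such that $\win_t\le\beta+O(\beta^2\log(2/\beta))$ for every $t$.
\end{corollary}

\begin{corollary}[Optimal Edge at a Prescribed Size]\label{cor:one}
For every $n$ and $t_0$, there is a protocol with all the properties in Corollary~\ref{cor:fast} that also satisfies $\win_{t_0}\le\beta_0+O(\beta_0^2\log(2/\beta_0))$, where $\beta_0=t_0/n$. The constants do not depend on $t_0$.
\end{corollary}

\subsection{Fairness of the Two-Phase Protocol (Proof of Theorem~\ref{thm:refine})}

The coalition may coordinate its play across the copies of \rlb, so the helpers need not be independent. The following lemma, proved in Appendix~\ref{app:refine}, takes the place of independence.

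\begin{lemma}\label{lem:parallel}
Let $q$ be the value of $\win(B)$ for a single copy of \rlb, and let $I_h$ indicate that helper $h$ is bad. For every strategy of $B$ and all numbers $\theta_h\ge1$,
\[
\Pr[I_h=1]\le q
\qquad\text{and}\qquad
\E\Big[\prod_h\theta_h^{I_h}\Big]\le\prod_h\big(1+(\theta_h-1)q\big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:refine}]
The round count follows from Theorem~\ref{thm:rlb}. If $\beta>\frac12-\delta\ge\frac14$, the claimed bound exceeds $1$ for a suitable constant. So let $\beta\le\frac12-\delta$. Then $q\le\min\{C_0\beta,1-c_0\}$.

Let $\rho_j$ be the fraction of entries of $f_j$ that are bad. Each player occurs at most $2^{\ell_0}/n+1$ times in $f_0$, so $\rho_0\le\beta+t/n^2\le\beta+\beta^2$. By \eqref{eq:lengths}, $\sum_{j<K}1/\ell_j\le2/\ell_*$.

Let $N_j$ be the number of bad helpers in step $j$, and let $I$ indicate that the last helper is bad. These variables are determined by the first phase. Given the history before step $j$, each pair $(x,z)$ has probability at most
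\begin{equation}\label{eq:point}
2^{N_j}\,2^{-(R+1)\ell_j},
\end{equation}
because the good helpers' bits have to agree with it. This has two consequences.

First, call step $j$ \emph{spoiled} if $\rho_{j+1}>\rho_j+\varepsilon_j$. For each $z$, apply \eqref{eq:sampler} to $S=\{w:f_j(w\oplus z)\in B\}$. It shows that at most $2^{3\ell_j}$ pairs $(x,z)$ spoil the step. By \eqref{eq:point} and Lemma~\ref{lem:parallel},
\begin{equation}\label{eq:spoil}
\Pr[\text{step $j$ is spoiled}]\le2^{3\ell_j}\Big(\frac{1+q}{2}\Big)^{(R+1)\ell_j}\le2^{-\ell_j}\le\varepsilon_j.
\end{equation}
Second, because of the shift $z$, the average of $\rho_{j+1}$ over all pairs $(x,z)$ is exactly $\rho_j$. Hence
\begin{equation}\label{eq:mult}
\E[\rho_{j+1}\mid\text{history before step $j$}]\le2^{N_j}\rho_j.
\end{equation}
Similarly, given the history before the last round, the leader is bad with probability at most $2^{\ell_*I}\rho_K$.

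We use \eqref{eq:spoil} for the early steps and \eqref{eq:mult} for the late ones. Let $J$ be the first index $j<K$ with $\eta(\ell_j)<2\log(1/\beta)$, or $J=K$ if there is none. Then
\[
\sum_{j<J}\varepsilon_j\le\beta^2\sum_{j<J}\frac1{\ell_j}\le\beta^2
\qquad\text{and}\qquad
\sum_{J\le j<K}\ell_j\le2\Lambda(\beta).
\]
Some step before $J$ is spoiled with probability at most $\beta^2$. If none is, then $\rho_J\le\beta+2\beta^2$. Condition on the first phase, apply \eqref{eq:mult} from step $J$ on, and then apply Lemma~\ref{lem:parallel}. This gives
\begin{align*}
\Pr[\text{leader is bad}]
&\le\beta^2+(\beta+2\beta^2)\,\E\Big[2^{\ell_*I+\sum_{J\le j<K}N_j}\Big]\\
&\le\beta^2+(\beta+2\beta^2)(1+2^{\ell_*}q)(1+q)^{2(R+1)\Lambda(\beta)}.
\end{align*}
Since $q\le C_0\beta$ and $\Lambda(\beta)\ge1$, this is at most $\beta\exp(O(\beta\Lambda(\beta)))$.

For resilience, note that $\sum_{j<K}\varepsilon_j\le2/\ell_*\le\min\{1/8,c_0/2\}$. So with probability at least $c_0/2$, no step is spoiled and the last helper is good. In that case $\rho_K\le\frac34+\frac18$ and $w$ is uniform. The leader is therefore good with probability at least $c_0/16$.
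\end{proof}

\section{Impossibility Results}\label{sec:lower}

In this section we show that the edge in Corollaries~\ref{cor:opt} and~\ref{cor:one} is optimal up to a constant factor. There is no restriction on the number of rounds or the length of messages, and the protocol may depend on $t$.

\begin{theorem}\label{thm:lower}
For every leader election protocol and every $t$ with $2\le t\le e^{-8}n$,
\[
\win_t\ge\beta+\frac{\beta^2\ln(1/\beta)}{816}.
\]
\end{theorem}

\begin{corollary}[The Optimal Cheaters' Edge]\label{cor:tight}
For $n\ge2e^8$ and $2\le t\le n/2$, the infimum of $\win_t$ over all protocols is $\beta+\Theta(\beta^2\log(1/\beta))$, with absolute constants.
\end{corollary}

The full proofs are in Appendix~\ref{app:lower}, and we give the intuition here. Split a random coalition into beneficiaries $T$ and workers $H$. Under honest play, the conditional probability that the leader is in $T$ starts at order $\beta$ and ends at $0$ or $1$. Measured by a smoothed entropy, its total movement is of order $\beta\log(1/\beta)$. The workers are responsible for a fraction of order $\beta$ of this movement, and they can turn their part into gain for $T$ by reweighting their messages.

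We stop the reweighting when its likelihood ratio, averaged over $T$, reaches $2$. The workers' own loss is then at most five times what they could gain for themselves. The smoothing ensures that stopping is rare unless the attack has already gained a lot, so little of the movement is forfeited.

\section{Conclusion}

Every coalition can be held to nearly its fair share in $O(\log^* n)$ rounds, without cryptography, and the optimal cheaters' edge is $\Theta(\beta\log(1/\beta))$. We do not know whether bounded edge is possible in $\log^* n+O(1)$ rounds, or whether the optimal edge at all sizes simultaneously requires $\Omega(\log\log n)$ rounds. Our results do not improve the dependence of the success probability on $\delta$, which was studied by Feige~\cite{Fei99}.

\appendix

\section{Deferred proofs from Section~\ref{sec:rlb}}\label{app:rlb}

\begin{proof}[Proof of Lemma~\ref{lem:maj}]
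Given the good inputs, call a node \emph{free} if the bad inputs can give it either value. By symmetry, a node that is not free is equally likely to be $0$ or $1$. The three children of a gate depend on disjoint inputs. A gate with no free child is not free. Given that it has exactly one free child, it is free when the other two disagree, which has probability $1/2$. So the probability that a gate is free is at most half the expected number of its free children. By induction, the root is free with probability $u\le b2^{-D}$. The value $\sigma$ is attainable with probability $u+(1-u)/2=(1+u)/2$.
\end{proof}

\section{Deferred proofs from Section~\ref{sec:refine}}\label{app:refine}

\begin{proof}[Proof of Lemma~\ref{lem:parallel}]
Pad all copies to the same number of rounds. Fix functions $\psi_h:\{0,1\}\to[0,\infty)$. Let $V_h$ be the largest expected value of $\psi_h(I_h)$ that $B$ can obtain in copy $h$ alone, as a function of the transcript of that copy.

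We claim that $\prod_hV_h$ is a supermartingale over the rounds. Fix the history before a round, and let $y_h$ be the good messages of that round in copy $h$. Let $U_h(y_h)$ be the maximum of the new value of $V_h$ over the bad messages in copy $h$. By backward induction, $\E[U_h(y_h)]$ is the old value of $V_h$. Whatever $B$ does, the new product is at most $\prod_hU_h(y_h)$. The $y_h$ are independent, which proves the claim.

Thus $\E[\prod_h\psi_h(I_h)]$ is at most the product of the initial values of the $V_h$. Taking $\psi_h(i)=\theta_h^i$ gives the second inequality. Taking $\psi_h(i)=i$ for one copy and the constant $1$ for the others gives the first.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fast}]
Take $\eta(\ell)=\log^2\ell$. Then $\Lambda(\beta)\le2^{\sqrt{2\log(1/\beta)}}$, so $\beta\Lambda(\beta)=O(1)$ and the bound follows from Theorem~\ref{thm:refine}. By \eqref{eq:lengths}, for $y$ above a constant, $\ell_j\le y^3$ implies $\ell_{j+1}\le18A\log^2y\le(\log y)^3$. Hence $K\le\log^* n+O(1)$.
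\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:opt}]
Take $\eta(\ell)=\ell/(4A)$. Then $\Lambda(\beta)\le8A\log(2/\beta)$, and $K\le1+\log\ell_0$ by \eqref{eq:lengths}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:one}]
Let $\eta_0=2\log(1/\beta_0)$. Take $\eta(\ell)=\max\{\log^2\ell,\eta_0\}$ for $\ell\ge4A\eta_0$, and $\eta(\ell)=\log^2\ell$ otherwise. The critical length is nowhere larger than in the proof of Corollary~\ref{cor:fast}, and $\Lambda(\beta_0)\le\max\{1,4A\eta_0\}$. If a step has $\eta(\ell_j)>\log^2\ell_j$, then $\ell_{j+1}\le2A\eta_0$ by \eqref{eq:lengths}. So there is at most one such step, and again $K\le\log^* n+O(1)$.
\end{proof}

\section{Deferred proofs from Section~\ref{sec:lower}}\label{app:lower}

\subsection{The Game Tree}

Let the players speak in a fixed order within each round, and break each message into binary choices. We may assume that both outcomes of every choice have honest probability at least $1/3$. Indeed, outcomes of probability $0$ can be deleted. An outcome of probability $p\in(0,1/3)$ can be generated by tossing a fair coin, rejecting the outcome on tails, and continuing with probability $2p$ on heads. This ends after finitely many doublings.

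The protocol is now a finite binary tree. Each internal node $v$ is owned by a player and has honest transition probabilities $p(c\mid v)\ge1/3$ to its children $c$. Each leaf names a leader. A \emph{tree strategy} of a coalition replaces the transition probabilities at the nodes that it owns. Every tree strategy can be carried out in the original protocol: the coalition sees the good messages of a round before it speaks, and it can sample the binary choices behind them from their conditional distribution.

Let $P$ be the honest law of the path, so that $P(v)$ is the probability of reaching $v$. For a set $S$ of players, let $V_S$ be the set of nodes that they own, let $M_S(v)=P(\text{leader}\in S\mid v)$, and let $\mu_S$ be the value of $M_S$ at the root. Let $\mu_S+\gamma(S)$ be the largest probability of $\{\text{leader}\in S\}$ under a tree strategy of $S$. Put $g=\win_t-\beta$.

\begin{lemma}\label{lem:pad}
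If $r\le t\le n/2$ and $S$ is a uniformly random set of $r$ players, then $\E[\gamma(S)]\le2g$. Also $\win_r-r/n\le2g$.
\end{lemma}

\begin{proof}
Suppose that a set of size $r$ has a strategy that wins with probability $w$. Add to it $t-r$ uniformly random other players, who play honestly. With $\pi=(t-r)/(n-r)\le\beta\le1/2$, the enlarged coalition wins with average probability
\[
w+\pi(1-w)=\beta+(1-\pi)(w-r/n).
\]
This is at most $\beta+g$, so $w-r/n\le2g$. The second claim follows. For the first, take $w=\mu_S+\gamma(S)$ and use $\E[\mu_S]=r/n$.
\end{proof}

\subsection{Tilting Towards a Set of Players}

Let $a=\sqrt\beta$. For a set $T$ of players, define $W_T=M_T+a$ and
\[
\Ent_T(v)=\sum_cp(c\mid v)\,W_T(c)\ln\frac{W_T(c)}{W_T(v)}\ \ge0.
\]
The inequality holds because $W_T$ is a martingale under $P$. Let $\varphi(x)=(x+a)\ln(1+x/a)-x$ and $\Phi=\varphi(1)$. Since $\varphi(0)=0$ and $0\le\varphi'(x)\le x/a$, we have $0\le\varphi(x)\le x^2/(2a)$. In particular,
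\begin{equation}\label{eq:phi}
\ln(1/a)-1\le\Phi\le\frac1{2a},
\end{equation}
where the lower bound is immediate from the definition.

The functions $\varphi(x)$ and $(x+a)\ln(x+a)$ differ by an affine function. So $\Ent_T(v)$ is the expected increase of $\varphi(M_T)$ at $v$. At a leaf, $M_T$ is $0$ or $1$. Summing over the internal nodes $v$ of the subtree rooted at $u$ therefore gives
\begin{equation}\label{eq:telescope}
\sum_{v\text{ in the subtree of }u}P(v)\Ent_T(v)=P(u)\big(\Phi\,M_T(u)-\varphi(M_T(u))\big).
\end{equation}

For a set $\mathcal A$ of internal nodes, the \emph{$T$-tilt on $\mathcal A$} uses the transition probabilities
\[
\tilde p(c\mid v)=p(c\mid v)\,W_T(c)/W_T(v)
\]
at the nodes of $\mathcal A$, and the honest ones elsewhere. Note that $0<\tilde p/p\le3$.

\begin{lemma}\label{lem:tilt}
Let $Q$ be the law of the $T$-tilt on $\mathcal A$, let $L=Q/P$ on the leaves, and let $G=Q(\text{leader}\in T)-\mu_T$. Then
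\[
G\ge\sum_{v\in\mathcal A}P(v)\Ent_T(v)
\qquad\text{and}\qquad
G\ge a\,\E_P[L\ln L].
\]
\end{lemma}

\begin{proof}
Evaluate $W_T$ at the leaf. Since $\E_P[L]=1$,
\[
G=\E_P[(L-1)W_T]\ge\E_P[W_T\ln L].
\]
Now $\ln L$ is the sum of $\ln(W_T(c)/W_T(v))$ over the edges $(v,c)$ of the path with $v\in\mathcal A$. Given that the path passes through $c$, the expected value of $W_T$ at the leaf is $W_T(c)$. So the right side equals $\sum_{v\in\mathcal A}P(v)\Ent_T(v)$.

For the second inequality, add up the expected increments of $W_T$ under $Q$:
\[
G=\sum_{v\in\mathcal A}Q(v)\,W_T(v)\sum_c\tilde p(c\mid v)\Big(\frac{\tilde p(c\mid v)}{p(c\mid v)}-1\Big).
\]
The inner sum is at least $\sum_c\tilde p\ln(\tilde p/p)\ge0$, and $W_T(v)\ge a$. The chain rule for relative entropy gives $G\ge a\,\E_Q[\ln L]=a\,\E_P[L\ln L]$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:lower} and Corollary~\ref{cor:tight}}

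\begin{proof}[Proof of Theorem~\ref{thm:lower}]
If $g>\beta$, the claim holds because $\beta\ln(1/\beta)<1$. So assume that $g\le\beta$. Let $(H,T)$ be a uniformly random pair of disjoint sets of players, of sizes $h=\lceil t/2\rceil$ and $\tau=\lfloor t/2\rfloor\ge t/3$. We bound from both sides the quantity
\[
\Sigma=\E_{H,T}\sum_{v\in V_H}P(v)\Ent_T(v).
\]

\emph{A lower bound on $\Sigma$.}
We have $\mu_T\le\win_t\le2\beta$, so $\varphi(\mu_T)\le\mu_T^2/(2a)\le\mu_T$. By \eqref{eq:telescope}, the sum of $P(v)\Ent_T(v)$ over all internal nodes is at least $(\Phi-1)\mu_T$. By Lemma~\ref{lem:tilt} with $\mathcal A=V_T$, the nodes of $V_T$ contribute at most $\gamma(T)$ to this sum. Given $T$, every other player is in $H$ with probability $h/(n-\tau)\ge\beta/2$. Finally, \eqref{eq:phi} and $\beta\le e^{-8}$ give $\Phi-1\ge\frac14\ln(1/\beta)$. Using $\E[\mu_T]\ge\beta/3$ and Lemma~\ref{lem:pad},
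\begin{equation}\label{eq:sigmalow}
\Sigma\ge\frac\beta2\Big(\frac{\beta\ln(1/\beta)}{12}-2g\Big)\ge\frac{\beta^2\ln(1/\beta)}{24}-g.
\end{equation}

\emph{The stopped attack.}
Fix $H$, and let $\E_T$ denote the average over $T$ given $H$. For each $T$, consider the $T$-tilt on all of $V_H$, and at each node take the ratio of its reaching probability to the honest one. Let $\mathcal U$ be the set of nodes at which the average of this ratio over $T$ is at least $2$ for the first time along the path from the root. Let $\mathcal A$ be the set of nodes of $V_H$ that are not in a subtree rooted at a node of $\mathcal U$. Neither $\mathcal U$ nor $\mathcal A$ depends on $T$.

Let $Q_T$ be the law of the $T$-tilt on $\mathcal A$. Define
\[
\bar L(v)=\E_T\big[Q_T(v)/P(v)\big],
\qquad
G_H=\E_T\big[Q_T(\text{leader}\in T)-\mu_T\big].
\]
The function $\bar L$ is a nonnegative martingale under $P$. It equals $1$ at the root and changes only along edges leaving $\mathcal A$. It is less than $2$ on $\mathcal A$ and grows by a factor of at most $3$ along an edge, so $\bar L\le6$ everywhere.

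\emph{The workers lose little.}
Let $L'=(6-\bar L)/5$. This is also a nonnegative martingale that starts at $1$ and changes only along edges leaving $V_H$. It is therefore the likelihood ratio of a tree strategy of $H$, namely the one with transition probabilities $p(c\mid v)L'(c)/L'(v)$ wherever $L'(v)>0$. Hence
\[
\frac{6\mu_H-\E_T[Q_T(\text{leader}\in H)]}{5}\le\mu_H+\gamma(H),
\]
that is, $\E_T[Q_T(\text{leader}\in H)]\ge\mu_H-5\gamma(H)$. The coalition $H\cup T$ has size $t$ and can induce $Q_T$. Averaging its winning probability over $H$ and $T$ gives
\[
\beta+g\ge\frac\tau n+\E[G_H]+\frac hn-5\,\E[\gamma(H)].
\]
By Lemma~\ref{lem:pad},
\begin{equation}\label{eq:GH}
\E[G_H]\le11g.
\end{equation}

\emph{Stopping is rare.}
Let $P(\mathcal U)=\sum_{u\in\mathcal U}P(u)$. The function $x\ln x-x+1$ is convex and nonnegative, and it exceeds $1/3$ for $x\ge2$. On every path through $\mathcal U$, the value of $\bar L$ at the leaf is at least $2$. The second inequality of Lemma~\ref{lem:tilt} and Jensen's inequality give
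\[
G_H\ge a\,\E_P\big[\bar L\ln\bar L-\bar L+1\big]\ge a\,P(\mathcal U)/3.
\]

\emph{An upper bound on $\Sigma$.}
Split $V_H$ into $\mathcal A$ and the nodes in the subtrees rooted at $\mathcal U$. Apply the first inequality of Lemma~\ref{lem:tilt} to the former and \eqref{eq:telescope} to the latter. Every node $u$ satisfies $\E_T[M_T(u)]\le\tau/(n-h)\le\beta$, so
\[
\E_T\sum_{v\in V_H}P(v)\Ent_T(v)\le G_H+\Phi\beta\,P(\mathcal U)\le(1+3a\Phi)\,G_H\le3G_H.
\]
Here we used $\beta=a^2$ and \eqref{eq:phi}. By \eqref{eq:GH}, $\Sigma\le33g$. Comparing with \eqref{eq:sigmalow} gives $34g\ge\beta^2\ln(1/\beta)/24$, which is the claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
The upper bound is Corollary~\ref{cor:opt} with $\delta=1/4$. For $t\le e^{-8}n$, the lower bound is Theorem~\ref{thm:lower}. For larger $t$, apply that theorem at size $r=\lfloor e^{-8}n\rfloor\ge2$. Since $r/n\ge e^{-8}/2$, it shows that $\win_r-r/n$ is at least a positive absolute constant. By Lemma~\ref{lem:pad}, so is $\win_t-\beta$.
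\end{proof}

\end{document}
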